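\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\tG}{\tilde{G}}

\begin{document}
\title{Complete Ricci-flat Metrics from Ancient Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Perelman associated to a Ricci flow a metric in high dimension whose Ricci curvature is small. We make this construction exact and complete. Suppose an ancient Ricci flow on a closed manifold $M$ emanates at a polynomial rate from a positive Einstein metric or from a nondegenerate shrinking soliton. Then for every large $N$ there is a complete Ricci-flat metric on $M\times\R^{N+1}$, and these metrics converge to the flow, uniformly in time, as $N\to\infty$. They are asymptotically conical and have generic holonomy. The flow needs no symmetry, and at late times it may be far from self-similar. As applications we obtain families of Ricci-flat metrics with a common cone from the unstable directions of any positive Einstein metric, and a Ricci-flat metric for each K\"ahler class of a K\"ahler--Einstein Fano manifold. The proof rests on elliptic estimates that do not depend on the dimension.
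\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and Main Result}
The subject of this article is the equation
\begin{equation}\label{RF}
\Ric(G)=0
\end{equation}
for a complete Riemannian metric $G$ on a noncompact manifold.

When the holonomy is special, \eqref{RF} follows from a first order system, and many solutions are known; see for example \cite{TY,BS}. Solutions with generic holonomy are harder to find. No closed simply connected example is known \cite{SS}. The classical noncompact examples come from an ansatz that turns \eqref{RF} into an ODE \cite{BB,Bohm,Wink}. In particular, B\"ohm \cite{Bohm} found a complete Ricci-flat warped product on $M\times\R^{N+1}$ for every positive Einstein manifold $M$ and every $N\ge2$. In dimension four, Li and Sun \cite{LS} recently obtained toric examples from harmonic maps.

Our starting point is the work of Chi \cite{Chi}. He constructed 1-parameter families of complete Ricci-flat metrics whose principal orbits are the three Wallach spaces, and one of these families passes through the $G_2$ metric of \cite{BS}. All members of a family are asymptotic to the same cone. The two slowest directions along which solutions approach this cone are the two directions along which the homogeneous Ricci flow leaves the normal Einstein metric. This suggests that deformations of Ricci-flat metrics with a fixed cone are governed by ancient Ricci flows. Since ancient flows exist without any symmetry, such a principle would reach well beyond ODE methods. We prove it for trivial bundles of large rank.

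Let $M$ be a closed connected manifold of dimension $m\ge2$. We write an ancient Ricci flow on $M$ in backward time, so that $\partial_\tau g=2\Ric(g)$ for $\tau\in[0,\infty)$. Perelman \cite[\S6]{Per} observed that the metric
\[
g(\tau)+2N\tau\,g_{\Sp^N}+\Big(\frac{N}{2\tau}+R\Big)d\tau^2,
\]
where $R$ is the scalar curvature of $g(\tau)$, is Ricci-flat up to an error that vanishes as $N\to\infty$. He used this to explain the reduced volume by Bishop--Gromov comparison. Approximate metrics of this kind were studied further in \cite{CT,BR}. The difficulty in passing to exact complete solutions is that the dimension grows while the error shrinks, and that the error has to be corrected over an infinite time interval.

We normalize a shrinking soliton $(g_*,f_*)$ on $M$ by
\[
\Ric(g_*)+\nabla^2f_*=\tfrac12g_*,\qquad \Delta f_*-|\nabla f_*|^2+f_*=0 .
\]
The second equation only fixes the additive constant in $f_*$. Positive Einstein metrics are the case $f_*=0$.

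\begin{definition}\label{emanate}
An ancient Ricci flow \emph{emanates from} $(g_*,f_*)$ if, after pulling back by a family of diffeomorphisms, it solves
\begin{equation}\label{flow}
\partial_\tau g=2\big(\Ric(g)+\nabla^2f\big),\qquad \tau\in[0,\infty),
\end{equation}
for some smooth functions $f(\tau)$, and there is $\delta\in(0,1]$ such that for all $j,k\ge0$,
\begin{equation}\label{rate}
\big\|(\tau\partial_\tau)^j(\tau^{-1}g-g_*)\big\|_{C^k}+\big\|(\tau\partial_\tau)^j(f-f_*)\big\|_{C^k}=O(\tau^{-\delta})\quad\text{as }\tau\to\infty.
\end{equation}
From now on $g(\tau)$ denotes the pulled-back flow, and $C^k$ norms on $M$ refer to $g_*$.
\end{definition}

\begin{definition}\label{admissible}
The soliton is \emph{admissible} if there are pairs $(g_N,f_N)$, defined for all large integers $N$ and converging smoothly to $(g_*,f_*)$, such that
\[
g_{Y}=g_N+2(N-1)e^{-2f_N/N}g_{\Sp^N}
\]
satisfies $\Ric(g_Y)=\frac12g_Y$ on $Y=M\times\Sp^N$.
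\end{definition}

Every positive Einstein metric is admissible, and so is every nondegenerate soliton (Proposition \ref{adm}). Some condition of this kind is unavoidable, because an $O(N+1)$-invariant Ricci-flat cone over $M\times\Sp^N$ has a warped product Einstein metric as its link.

\begin{theorem}\label{main1}
Let $g(\tau)$ be an ancient Ricci flow on $M$ that emanates from an admissible soliton. For every sufficiently large $N$ there is a smooth complete $O(N+1)$-invariant Ricci-flat metric $G_N$ on $M\times\R^{N+1}$ with the following property. Put $\tau=|x|^2/2N$ for $x\in\R^{N+1}$. Then, as $N\to\infty$,
\[
\sup_{M\times\R^{N+1}}\big|G_N-(g(\tau)+dx^2)\big|_{g(\tau)+dx^2}\to0,\qquad
\sup_{x}\ \frac{\big\|G_N|_{M\times\{x\}}-g(\tau)\big\|_{C^2}}{1+\tau}\to0 .
\]
\end{theorem}

\begin{definition}
A metric $G$ is \emph{asymptotically conical (AC)} if, outside a compact set, it can be identified with a metric on the end of a cone $\cC=d\rho^2+\rho^2g_L$ so that $|\nabla^j(G-\cC)|=O(\rho^{-j-\mu})$ for all $j$ and some $\mu>0$.
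\end{definition}

\begin{theorem}\label{main2}
For large $N$, the metric $G_N$ is AC, and its cone is the Ricci-flat cone over a multiple of $g_Y$. Its restricted holonomy group is $SO(m+N+1)$, and it is linearly stable. As $N\to\infty$, its asymptotic volume ratio tends to the Gaussian density $(4\pi e)^{-m/2}\int_Me^{-f_*}dv_{g_*}$ of the soliton.
\end{theorem}

The cone depends on the soliton but not on the flow, so families of flows give families of Ricci-flat metrics with one cone. For an Einstein metric $g_*$, let $E$ be the span of the transverse traceless eigentensors of $\nabla^*\nabla-2\mathring R$ with negative eigenvalue, where $(\mathring Rh)_{ij}=R_{iajb}h^{ab}$. Let $I$ be the isometry group of $g_*$.

\begin{theorem}\label{main3}
Let $(M,g_*)$ be a closed Einstein manifold with $\Ric=\frac12g_*$. Consider complete AC Ricci-flat metrics of generic holonomy on $M\times\R^{N+1}$ whose cone has the product Einstein metric on $M\times\Sp^N$ as link.
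\begin{enumerate}[(1)]
\item For large $N$, their homothety classes contain a compact family of dimension at least $\dim(E/I)$.
\item Suppose $g_*$ is K\"ahler. Then every K\"ahler class on $M$ contains a K\"ahler metric that is the $C^2$ limit, as $N\to\infty$, of the restrictions of such Ricci-flat metrics to $M\times\{0\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For the normal metric on each Wallach space, $\dim(E/I)\ge2$. For a K\"ahler--Einstein Fano manifold, $\dim E\ge b_2-1$ \cite{CHI}. A smooth cubic surface, which has no Killing fields, therefore gives at least six parameters. Along sequences of B\"ohm's compact Einstein metrics on a fixed manifold, $\dim E$ is unbounded \cite{Ver}. Part (2) is a statement in the large, since the class may be as close to the boundary of the K\"ahler cone as one likes. The stability in Theorem \ref{main2} contrasts with dimension four, where the known families of generic holonomy are unstable \cite{BO,Oz}.
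\end{remark}

\begin{remark}
The lower bound on $N$ depends on the flow and is not explicit. Thus our theorems do not contain those of \cite{Chi}, which concern nontrivial bundles of small rank. We do not treat collapsed or Type II ancient flows, or flows that approach their soliton more slowly than every power of $\tau$.
\end{remark}

\subsection{Organization}
In Section \ref{approx} we build an approximate solution from the flow and the cone, and we record how its geometry depends on $N$. Section \ref{complete} contains the analysis. We prove a Schauder estimate with constants independent of $N$, construct a uniformly bounded right inverse of the linearized operator, and deduce Theorem \ref{main1}. Theorem \ref{main2} is proved in Section \ref{limit}, and Theorem \ref{main3} in Section \ref{families}.

Throughout, $n=m+N$, $X=M\times\R^{N+1}$, $Z=M\times\{0\}$ and $\tau=|x|^2/2N$. The integer $N$ is always large, and constants do not depend on it unless we say so. The norm $|\cdot|$ of a tensor is the Hilbert--Schmidt norm. We write $A*B$ for a sum of boundedly many contractions in which indices of $A$ are paired only with indices of $B$. By the Cauchy--Schwarz inequality, $|A*B|\le C|A||B|$ in every dimension. A trace of a single tensor satisfies no such bound, so traces need separate attention.

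\section{Approximate Solution}\label{approx}
\subsection{Ricci-flat Cone and Its Smooth Extension}
For $\epsilon$ near $0$ define
\[
\mathcal W_\epsilon(g,f)=\int_M\Big(R+(1-\epsilon)|\nabla f|^2+\frac{e^{2\epsilon f}-1}{2\epsilon}+1-\frac m2\Big)e^{-f}dv_g .
\]
This is smooth in $\epsilon$, and $\mathcal W_0$ is a form of Perelman's entropy with $(g_*,f_*)$ as a critical point. We call the soliton \emph{nondegenerate} if the null space of the Hessian of $\mathcal W_0$ consists of the Lie derivatives of $(g_*,f_*)$.

\begin{proposition}\label{adm}
Positive Einstein metrics and nondegenerate solitons are admissible.
\end{proposition}
\begin{proof}
In the Einstein case take $g_N=g_*$ and $f_N=0$.

In general, $\mathcal W_{1/N}$ is a constant multiple of $\int_Y(R_Y-\frac{n-2}2)\,dv$ evaluated on the warped products of Definition \ref{admissible}. These are all the $O(N+1)$-invariant metrics on $Y$. By symmetric criticality, critical points of $\mathcal W_{1/N}$ give $\Ric(g_Y)=\frac12g_Y$. The Euler--Lagrange system of $\mathcal W_\epsilon$ is equivalent to
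\[
\Ric+\nabla^2f-\epsilon\,df\otimes df=\tfrac12g,\qquad \Delta f-|\nabla f|^2+\frac{e^{2\epsilon f}-1}{2\epsilon}=0 .
\]
At a covector $\xi\neq0$, the kernel of its symbol consists of the pairs $(\xi\otimes v+v\otimes\xi,0)$. The system is thus elliptic modulo diffeomorphisms, and nondegeneracy makes the Hessian of $\mathcal W_0$ invertible on a slice for the diffeomorphism group \cite{Ebin}. For small $\epsilon$, the implicit function theorem gives a critical point of $\mathcal W_\epsilon$ on the slice. By diffeomorphism invariance it is an unconstrained critical point. Elliptic regularity gives smooth convergence as $\epsilon\to0$.
\end{proof}

For earlier work on such warped products and their soliton limits, see \cite{LPP,Case}.

With $\rho^2=2(n-1)\tau$, the Ricci-flat cone over $g_Y/2(n-1)$ is
\begin{equation}\label{cone}
\cC=\frac{n-1}{2\tau}d\tau^2+\tau g_Y=\tau g_N+\Big(1+\frac{a_N}N\Big)dx^2+\frac{b_N}{\tau}d\tau^2
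\end{equation}
on $X\setminus Z$, where
\[
a_N=(N-1)e^{-2f_N/N}-N,\qquad b_N=\tfrac12(m-1-a_N).
\]
Here we used $dx^2=\frac N{2\tau}d\tau^2+2N\tau g_{\Sp^N}$. Note that $a_N\to-1-2f_*$ smoothly. Our approximate solution is
\begin{equation}\label{Gtilde}
\tG=\gamma+\Big(1+\frac aN\Big)dx^2+\frac{b_N}{1+\tau}d\tau^2,\qquad
\gamma=g(\tau)+\tau(g_N-g_*),\qquad a=a_N-2(f(\tau)-f_*).
\end{equation}
Since $\tau$ is a smooth function of $x$, the tensor $\tG$ is smooth across $Z$. For large $N$ it is a complete metric on $X$.

\subsection{Coordinate Change}
Fix a finite atlas of $M$ by relatively compact charts, with coordinates $p=(p^1,\dots,p^m)$. A \emph{cell of scale} $T\in\{1,2,4,\dots\}$ is the part of $X$ over one chart where $T/4<1+\tau<4T$. In such a cell we divide the metric and $\tau$ by $T$, and we divide $x$ by $\sqrt T$. The relation $\tau=|x|^2/2N$ is preserved, and the rescaled $\tau$ is bounded. Cells of the cone are defined in the same way, with $T/4<\tau<4T$ and $T\in2^{\mathbb Z}$.

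In the rescaled coordinates put $y=x/N$ and $\sE=\mathrm{Id}_{\R^{N+1}}/N$. We call a family of arrays, indexed by $N$ and by cells, \emph{tame} if it is a sum of boundedly many tensor products of copies of $y$ and $\sE$ with arrays that carry only $p$-indices, depend only on $(p,\tau)$, and have uniformly bounded derivatives of each order. We have
\begin{equation}\label{rules}
\partial_x\tau=y,\quad \partial_xy=\sE,\quad |y|^2=\frac{2\tau}N,\quad \sE y=\frac yN,\quad \sE^2=\frac{\sE}N,\quad \operatorname{tr}\sE=1+\frac1N .
\end{equation}
Hence derivatives, products and \emph{all} contractions of tame arrays are tame. Tame arrays are uniformly bounded. Any block of a tame array with a free $x$-index has norm $O(N^{-1/2})$.

Let $L=\nabla^*\nabla-2\mathring R$ be the Einstein operator of $\tG$ on symmetric 2-tensors, and let $L_\cC$ be that of $\cC$.

\begin{proposition}\label{geometry}
\begin{enumerate}[(1)]
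\item There is a constant $K$ with $|\Rm(\tG)|\le K/(1+\tau)$ and $|\Rm(\cC)|\le K/\tau$. With respect to $\tG$,
\begin{equation}\label{tau}
\Delta\tau=1+O(N^{-1}),\qquad |\nabla\tau|^2\le C\tau/N,\qquad |\nabla^2\tau|\le C .
\end{equation}
\item In a cell of scale $T$, the array $T^{\delta}\Ric(\tG)$ is tame. In each fixed cell, $\Ric(\tG)$ and its first derivatives tend to zero uniformly as $N\to\infty$.
\item In a cell of scale $T$,
\begin{equation}\label{Lform}
TL=-\Delta_x-\hat\gamma^{ij}\partial_i\partial_j+A_2*\partial^2+A_1*\partial+A_0*{},
\end{equation}
where $\hat\gamma=\gamma/T$, the indices $i,j$ are $p$-indices, the $A_k$ are tame, and $|A_2|=O(N^{-1/2})$. The same holds for $L_\cC$, with $\tau g_N$ in place of $\gamma$. On $\{\tau\ge1\}\subset X$ we have $T(L-L_\cC)=T^{-\delta}\sum_{k\le2}A_k'*\partial^k$ with $A_k'$ tame.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{rate}, the rescaled metric is block diagonal, with a tame uniformly positive $p$-block $\hat\gamma$ and an $x$-block $k=\mathrm{Id}+a\sE+b\,y\otimes y$, where $a$ and $b$ are tame. By \eqref{rules}, $k^{-1}$ has the same form. So the Christoffel symbols, the curvature and the Ricci tensor are tame. The same argument applies to $\cC$. This gives the curvature bounds, and \eqref{tau} follows from \eqref{rules}.

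Expand $\nabla^*\nabla h$ in coordinates. The only term in which two indices of $\partial^kh$ are traced without a tame factor between them is $\Delta_xh$. This gives \eqref{Lform}, with $A_2=\mathrm{Id}-k^{-1}$.

On $\{\tau\ge1\}$, the rescaled difference $\tG-\cC$ is $T^{-\delta}$ times a tame array, by \eqref{rate}, \eqref{cone} and \eqref{Gtilde}. The same is then true for the differences of the inverse metrics, the Christoffel symbols and the curvatures. Since $\Ric(\cC)=0$, this proves the rest of (3) and the first claim in (2).

It remains to consider a fixed cell. The blocks of $\Ric(\tG)$ with an $x$-index are $O(N^{-1/2})$. For the $p$-block we use
\[
\Ric_{ij}=\partial_c\Gamma^c_{ij}-\partial_i\partial_j\ell+\Gamma^c_{ij}\partial_c\ell-\Gamma^c_{id}\Gamma^d_{jc},\qquad \ell=\tfrac12\log\det\hat\gamma+\tfrac12\log\det k .
\]
The $x$-part of $\Gamma_{ij}$ is $-\frac12\partial_\tau\hat\gamma_{ij}\,k^{-1}y$, and its divergence is $-\frac12\partial_\tau\hat\gamma_{ij}+O(N^{-1})$. Also $\frac12\log\det k=\frac12a+O(N^{-1})$. In the last two terms, every sum over an $x$-index is $O(N^{-1})$ by \eqref{rules}. Therefore
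\[
\Ric(\tG)|_{TM}=\Ric(\gamma)-\tfrac12\nabla^2_\gamma a-\tfrac12\partial_\tau\gamma+O(N^{-1}),
\]
and the error bound holds for derivatives as well. As $N\to\infty$ we have $\gamma\to g$ and $a\to-1-2f$. The right side then tends to zero by \eqref{flow}.
\end{proof}

\subsection{Gauge Fixing and Linearization}
For $G=\tG+h$ let $W^c=G^{ab}(\Gamma^c_{ab}(G)-\Gamma^c_{ab}(\tG))$ be DeTurck's vector field. We shall solve
\begin{equation}\label{deturck}
-2\Ric(G)+\mathcal L_WG=0 .
\end{equation}
Let $\nabla$ and $R$ refer to $\tG$, and let all indices run over $X$. By \cite[Lemma 2.1]{Shi}, the left side of \eqref{deturck} equals
\begin{multline*}
G^{ab}\nabla_a\nabla_bh_{ij}-G^{ab}G_{ip}\tG^{pq}R_{jaqb}-G^{ab}G_{jp}\tG^{pq}R_{iaqb}\\
+\tfrac12G^{ab}G^{pq}\big(\nabla_ih_{pa}\nabla_jh_{qb}+2\nabla_ah_{jp}\nabla_qh_{ib}-2\nabla_ah_{jp}\nabla_bh_{iq}\\
-2\nabla_jh_{pa}\nabla_bh_{iq}-2\nabla_ih_{pa}\nabla_bh_{jq}\big).
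\end{multline*}
Expanding $G^{-1}$ in powers of $h$ turns \eqref{deturck} into
\begin{equation}\label{eqh}
Lh=-2\Ric(\tG)-h\circ\Ric(\tG)-\Ric(\tG)\circ h+Q(h).
\end{equation}
Here $Q(h)$ is a power series whose terms have the form
\[
h^{j+1}*\nabla^2h,\qquad h^{j}*\nabla h*\nabla h,\qquad h^{j+2}*\Rm\qquad(j\ge0),
\]
where $h^j$ stands for $j$ factors of $h$. What matters in Shi's formula is that no factor $h$, $\nabla h$ or $\nabla^2h$ in $Q$ is traced with itself.

\section{Completeness}\label{complete}
We now correct $\tG$ by a tensor that is small on all of $X$, so that the resulting metric is still complete. Proposition \ref{geometry} gives no rate for the decay of the error in $N$. All linear and nonlinear estimates must therefore be uniform in $N$.

\subsection{Estimates Independent of the Dimension}
For a map $F$ from $\R^m\times\R^{N+1}$ to a Euclidean space put $\|F\|_0=\sup|F|$ and $\|F\|_k=\sum_{j\le k}\|\partial^jF\|_0$ for $k=1,2$. Lipschitz maps are allowed when $k=1$. Define
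\begin{align*}
\|F\|_{1/2}&=\sup_{\sigma>0}\ \sigma^{-1/2}\inf\big\{\|F_0\|_0+\sigma\|F_1\|_1:\ F=F_0+F_1\big\},\\
\|F\|_{5/2}&=\|F\|_2+\|\partial^2F\|_{1/2}+\|\Delta_xF\|_{1/2}.
\end{align*}
Then $\|F\|_0\le\|F\|_{1/2}\le\|F\|_1$. For fixed $N$ the two new norms are equivalent to the $C^{0,1/2}$ and $C^{2,1/2}$ norms. The term $\Delta_xF$ is listed separately because it is a trace. The next proof follows Lunardi's interpolation method \cite{Lun96}; for related estimates in infinitely many variables see \cite{CD,PZ}.

\begin{lemma}\label{flat}
Let $\Delta_0=\Delta_x+\gamma_0^{ij}\partial_i\partial_j$, where $\gamma_0$ lies in a compact set of positive definite $m\times m$ matrices. For compactly supported $u\in C^{2,1/2}$ and $\eta>0$,
\begin{align}
\|u\|_{5/2}&\le C\big(\|\Delta_0u\|_{1/2}+\|u\|_0\big),\label{sch}\\
\|u\|_2&\le\eta\|u\|_{5/2}+C_\eta\|u\|_0 .\label{interp}
\end{align}
Moreover,
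\begin{equation}\label{product}
\|F*F'\|_{1/2}\le C\big(\|F\|_0\|F'\|_{1/2}+\|F\|_{1/2}\|F'\|_0\big).
\end{equation}
\end{lemma}
\begin{proof}
After a linear change of the $p$-variables, $\Delta_0$ is the Euclidean Laplacian. Its heat semigroup is $P_tF(z)=\mathbb E\,F(z+\sqrt{2t}\,\xi)$ with $\xi$ standard Gaussian. For a multi-index $\nu$ we have $\partial^\nu P_tF=(2t)^{-|\nu|/2}\,\mathbb E[H_\nu(\xi)F(z+\sqrt{2t}\,\xi)]$, where the Hermite polynomials $H_\nu/\sqrt{\nu!}$ are orthonormal. Bessel's inequality gives
\[
|\partial^jP_tF|^2=\sum_{|\nu|=j}\frac{j!}{\nu!}|\partial^\nu P_tF|^2\le j!\,(2t)^{-j}\|F\|_0^2 .
\]
Apply this to $F_0$, apply it with $j-1$ to $\partial F_1$, and take $\sigma=\sqrt t$. We obtain
\begin{equation}\label{heat}
\|\partial^jP_tF\|_0\le Ct^{\frac14-\frac j2}\|F\|_{1/2},\qquad j=2,3 .
\end{equation}

For $\lambda\ge1$ and $F=(\lambda-\Delta_0)u$ we have $u=\int_0^\infty e^{-\lambda t}P_tF\,dt$. Hence
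\begin{equation}\label{resolvent}
\|u\|_1\le C\lambda^{-1/2}\|F\|_0,\qquad \|\partial^2u\|_0\le C\lambda^{-1/4}\|F\|_{1/2}.
\end{equation}
For $\sigma\le1$, split the integral for $\partial^2u$ at $t=\sigma^2$. By \eqref{heat}, the first part has $\|\cdot\|_0\le C\sigma^{1/2}\|F\|_{1/2}$ and the second has $\|\cdot\|_1\le C\sigma^{-1/2}\|F\|_{1/2}$. So $\|\partial^2u\|_{1/2}\le C\|F\|_{1/2}$.

The first estimate in \eqref{resolvent}, with $\lambda$ large, gives $\|u\|_1\le\eta\|\Delta_0u\|_0+C_\eta\|u\|_0$. The second gives $\|\partial^2u\|_0\le\eta\|\Delta_0u\|_{1/2}+C_\eta\|u\|_1$. Finally, $\Delta_0-\Delta_x$ involves only $m$ variables, so it is bounded by $C\partial^2$. These facts imply \eqref{sch} and \eqref{interp}.

For \eqref{product}, compose $F_1$ with the nearest point projection onto the ball of radius $\|F\|_0$. This increases neither $\|F-F_1\|_0$ nor $\|F_1\|_1$, so we may assume $\|F_1\|_0\le\|F\|_0$. Do the same for $F'$, and use the splitting $F*F'=(F_0*F'+F_1*F_0')+F_1*F_1'$.
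\end{proof}

Choose a partition of unity $\{\zeta\}$ subordinate to the cells and consisting of tame functions of $(p,\tau)$. Let $w(T)>0$ be a weight with $w(2T)/w(T)$ bounded above and below. For a symmetric 2-tensor $h$ define
\[
\|h\|_{k,w}=\sup_{\text{cells}}\ w(T)^{-1}\,\|T^{-1}\zeta h\|_k ,
\]
using the components in the rescaled coordinates. Transition maps act by fixed diffeomorphisms on $p$ and by bounded dilations on $x$. So different partitions give norms that are equivalent uniformly in $N$. We use the same notation on the cone.

For $w=T^{-\beta}$ we write $\|h\|_{k,\beta}$. Thus $\|h\|_{0,\beta}$ is comparable to $\sup(1+\tau)^\beta|h|$. Let $\cB^k_\beta$ be the Banach space of $O(N+1)$-invariant tensors on $X$ with $\|h\|_{k,\beta}<\infty$. By Proposition \ref{geometry} and \eqref{product}, the operators $L:\cB^{5/2}_\beta\to\cB^{1/2}_{\beta+1}$ are uniformly bounded, and
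\begin{equation}\label{residual}
e_N:=\|\Ric(\tG)\|_{1/2,\,1+\delta/2}\to0 .
\end{equation}

\begin{lemma}\label{schauder}
We have $\|h\|_{5/2,w}\le C\big(\|Lh\|_{1/2,w/T}+\|h\|_{0,w}\big)$ whenever the right side is finite. The same holds for $L_\cC$ on the cone.
\end{lemma}
\begin{proof}
For fixed $N$, the ordinary Schauder estimates show that the left side is finite. Let $\eta>0$. Refine the partition in the variables $(p,\tau)$ so that $\hat\gamma^{-1}$ is within $\eta$ of a constant matrix near the support of each $\zeta$. Let $\Delta_0$ be the corresponding operator, and take $N$ so large that $|A_2|\le\eta$. Put $u=T^{-1}\zeta h$. By \eqref{Lform} and \eqref{product},
\[
\|(TL+\Delta_0)u\|_{1/2}\le C\eta\|u\|_{5/2}+C_\eta\|u\|_2,
\]
where $C$ does not depend on $\eta$. Fix $\eta$ so small that the first term can be absorbed in \eqref{sch}. The commutator $[TL,\zeta]$ is a first order operator with tame coefficients, because $\Delta_x\zeta$ is tame. Taking the supremum over cells gives
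\[
\|h\|_{5/2,w}\le C\big(\|Lh\|_{1/2,w/T}+\|h\|_{2,w}\big).
\]
Now apply \eqref{interp}.
\end{proof}

\subsection{Right Inverse}
The inverse is built in two steps. On rapidly decaying tensors the maximum principle suffices. This is the elliptic counterpart of solving a parabolic equation forward in time, and it is the reason why no nondegeneracy of the flow is needed. Slowly decaying tensors are handled on the cone.

\begin{lemma}\label{fast}
Let $\kappa=2K+3$. Then $L:\cB^{5/2}_\kappa\to\cB^{1/2}_{\kappa+1}$ is an isomorphism with uniformly bounded inverse.
\end{lemma}
\begin{proof}
Let $\psi=(1+\tau)^{-\beta}$ with $\beta\in\{\kappa-1,\kappa\}$. For large $N$, \eqref{tau} gives
\begin{equation}\label{barrier}
-\Delta\psi\ge\frac{2K+1}{1+\tau}\,\psi .
\end{equation}
Where $h\ne0$, Kato's inequality gives $\Delta|h|\ge-|Lh|-2K|h|/(1+\tau)$. Suppose $|h|/\psi$ attains a positive maximum $\mu$ at an interior point. There $\Delta(|h|-\mu\psi)\le0$, and so
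\[
\mu\le\sup\,(1+\tau)|Lh|/\psi .
\]
Take $\beta=\kappa$. It follows that the Dirichlet problem for $Lh=F$ on $\{\tau\le j\}$ is uniquely solvable, with $|h|\le C\|F\|_{0,\kappa+1}\psi$. Letting $j\to\infty$ gives an invariant solution on $X$ with the same bound, and Lemma \ref{schauder} estimates its norm. Taking $\beta=\kappa-1$ proves injectivity.
\end{proof}

\begin{lemma}\label{slow}
Let $0<\beta'<\beta$. For large $N$ there is a linear operator $S$, defined on tensors $F\in\cB^{1/2}_{\beta+1}$ supported in $\{\tau\ge1\}$, such that $SF$ is invariant, $L_\cC SF=F$ on the cone, and
\[
\|SF\|_{5/2,w}\le C\|F\|_{1/2,\beta+1},\qquad w=T^{-\beta'}+T^{-\beta}.
\]
\end{lemma}
\begin{proof}
Put $s=\log\tau$ and $\varepsilon=2/(n-1)$. Identify tensors along the rays of the cone by parallel transport. Then
\[
\tau L_\cC=-\varepsilon\partial_s^2-\partial_s+\sA .
\]
Here $\sA=\nabla^*\nabla-2\mathring R$ acts on the restriction of the tensor bundle to the slice $\{\tau=1\}=(Y,g_Y)$, with the connection and curvature of the cone. We let $\sA$ act on invariant sections and give $Y$ total measure one. Then $\sA$ is self-adjoint and $\sA\ge-2K$.

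By Kato's inequality, $|e^{-t\sA}v|\le e^{2Kt}e^{t\Delta_Y}|v|$. For invariant $v$, the function $|v|$ lives on $M$, where $\Delta_Y$ is the operator $\Delta_{g_N}-\nabla f_N\cdot\nabla$. These operators converge smoothly on the fixed manifold $M$, so their heat kernels at time $1$ are uniformly bounded. Hence $\|e^{-\sA}\|_{L^2\to L^\infty}\le C$. By the spectral theorem,
\begin{equation}\label{calculus}
\|\varphi(\sA)\|_{L^\infty\to L^\infty}\le C\sup_{\lambda\ge-2K}|e^\lambda\varphi(\lambda)|
\end{equation}
for every Borel function $\varphi$. Let $\Pi$ be the spectral projection onto $[-2K,-\beta')$. By \eqref{calculus}, $\Pi$ is uniformly bounded on $L^\infty$, and
\[
\|e^{-t\sA}(1-\Pi)\|_{L^\infty\to L^\infty}\le Ce^{\beta't}\qquad(t\ge0).
\]
For $t\ge1$ this is \eqref{calculus} again, and for $t\le1$ it follows from Kato's inequality.

Set $\phi(s)=\tau F$. We may assume $|\phi(s)|\le e^{-\beta s}$, and we know that $\phi(s)=0$ for $s\le0$. The semigroup generated by $\varepsilon\partial_s^2+\partial_s$ is $q_t\phi(s)=\mathbb E\,\phi(s+t+\sqrt{2\varepsilon t}\,\xi)$, so
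\[
|q_t\phi(s)|\le e^{-\beta s}e^{-(\beta-\varepsilon\beta^2)t}.
\]
For large $N$ we have $\varepsilon\beta^2\le\frac12(\beta-\beta')$. Then
\[
h_+=\int_0^\infty e^{-t\sA}(1-\Pi)\,q_t\phi\,dt
\]
satisfies $|h_+|\le Ce^{-\beta s}$ and solves $\tau L_\cC h_+=(1-\Pi)\phi$ in the sense of distributions.

For $\lambda\in[-2K,-\beta')$ and large $N$ we have $\sqrt{1+4\varepsilon\lambda}\ge\frac12$. The roots $\sigma_-<\sigma_+$ of $\varepsilon\sigma^2-\sigma-\lambda=0$ are then real and larger than $\beta'$. Define
\[
J_t(\lambda)=\frac{e^{-\sigma_-t}-e^{-\sigma_+t}}{\sqrt{1+4\varepsilon\lambda}}
\]
for these $\lambda$, and $J_t(\lambda)=0$ otherwise. For these $\lambda$ we have $J_0=0$, $\varepsilon\,\partial_tJ_t|_{t=0}=1$ and $|J_t|\le2e^{-\beta't}$. So
\[
h_-(s)=-\int_{-\infty}^sJ_{s-s'}(\sA)\,\phi(s')\,ds'
\]
solves $\tau L_\cC h_-=\Pi\phi$, and $|h_-|\le Ce^{-\beta's}$ by \eqref{calculus}. Put $SF=h_++h_-$ and apply Lemma \ref{schauder}.
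\end{proof}

The loss from $\beta$ to $\beta'$ makes it unnecessary to know anything about the spectrum of $\sA$. In particular, infinitesimal Einstein deformations of $Y$ cause no trouble.

\begin{proposition}\label{inverse}
There are uniformly bounded linear operators $\mathcal R:\cB^{1/2}_{1+\delta/2}\to\cB^{5/2}_{\delta/4}$ with $L\mathcal R=\mathrm{Id}$.
\end{proposition}
\begin{proof}
Let $\chi(\tau)$ be a cutoff function that vanishes for $\tau\le1$ and equals $1$ for $\tau\ge2$. Put $\beta_j=\frac\delta2+\frac{3\delta}4j$, and let $S_j$ be the operator of Lemma \ref{slow} for $(\beta',\beta)=(\beta_j-\frac\delta4,\beta_j)$. Given $F_0\in\cB^{1/2}_{1+\beta_0}$, define
\[
h_j=\chi S_j(\chi F_j),\qquad F_{j+1}=F_j-Lh_j .
\]
Then $\|h_j\|_{5/2,\beta_j-\delta/4}\le C\|F_j\|_{1/2,1+\beta_j}$. On $\{\tau>2\}$ we have $F_{j+1}=(L_\cC-L)h_j$. So Proposition \ref{geometry}(3) gives
\[
\|F_{j+1}\|_{1/2,1+\beta_{j+1}}\le C\|F_j\|_{1/2,1+\beta_j}.
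\]
Stop at the first $l$ with $\beta_l\ge\kappa$; this $l$ does not depend on $N$. Set $\mathcal RF_0=h_0+\dots+h_{l-1}+L^{-1}F_l$, with $L^{-1}$ from Lemma \ref{fast}.
\end{proof}

\subsection{Complete Solution}
\begin{lemma}\label{fixed}
For large $N$, equation \eqref{eqh} has a smooth solution with $\|h\|_{5/2,\delta/4}\le Ce_N$.
\end{lemma}
\begin{proof}
Write $\|\cdot\|$ for the norm of $\cB^{5/2}_{\delta/4}$. Each term of $Q$ is at least quadratic in $h$, and no factor is traced with itself. We can therefore form it by adding one factor at a time with a $*$-product. The Christoffel symbols and the curvature are tame, so \eqref{product} gives constants $c,C>0$ with
\[
\|Q(h)-Q(h')\|_{1/2,1+\delta/2}\le C(\|h\|+\|h'\|)\|h-h'\|\qquad\text{for }\|h\|,\|h'\|\le c .
\]
Likewise $\|h\circ\Ric(\tG)\|_{1/2,1+\delta/2}\le Ce_N\|h\|$. Apply $\mathcal R$ to the right side of \eqref{eqh}. By \eqref{residual}, for large $N$ the resulting map is a contraction of a ball of radius $Ce_N$. Its fixed point solves \eqref{eqh} and is smooth by elliptic regularity.
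\end{proof}

\begin{lemma}\label{gauge}
The metric $G_N=\tG+h$ is complete and Ricci-flat, and $W=0$.
\end{lemma}
\begin{proof}
It is complete because $|h|<\frac12$ everywhere. We use the argument of \cite{FLW}. The contracted Bianchi identity applied to \eqref{deturck} gives $\Delta W+\Ric(W)=0$. Also $\Ric(W,W)=\frac12W(|W|^2)$ by \eqref{deturck}. Hence
\[
\Delta|W|^2+W(|W|^2)=2|\nabla W|^2\ge0 .
\]
For fixed $N$ we have $|W|=O(|\nabla h|)$, which tends to zero at infinity. The maximum principle gives $W=0$, and then $\Ric(G_N)=0$.
\end{proof}

By \eqref{Gtilde} and \eqref{rules}, the norm of $\tG-(g(\tau)+dx^2)$ tends to zero uniformly on $X$. Its restriction to $M\times\{x\}$ is $\tau(g_N-g_*)$. Together with Lemmas \ref{fixed} and \ref{gauge}, this proves Theorem \ref{main1}.

\section{Asymptotic Limit and Holonomy}\label{limit}
\begin{lemma}\label{AC}
The metric $G_N$ is AC with cone $\cC$, and its asymptotic volume ratio tends to $(4\pi e)^{-m/2}\int_Me^{-f_*}dv_{g_*}$.
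\end{lemma}
\begin{proof}
In the rescaled cells, $G_N-\cC=(\tG-\cC)+h$ is $O(T^{-\delta/4})$ in $C^{2,1/2}$. For fixed $N$, elliptic estimates for \eqref{eqh} give the same decay for all derivatives. The asymptotic volume ratio is the volume of the link divided by $|\Sp^n|$, namely
\[
\Big(\frac{N-1}{n-1}\Big)^{N/2}\cdot\frac{|\Sp^N|}{(2(n-1))^{m/2}\,|\Sp^n|}\cdot\int_Me^{-f_N}dv_{g_N}.
\]
The first factor tends to $e^{-m/2}$. By Stirling's formula, the second tends to $(4\pi)^{-m/2}$.
\end{proof}

\begin{lemma}\label{holonomy}
For large $N$, the restricted holonomy group of $G_N$ is $SO(n+1)$.
\end{lemma}
\begin{proof}
The group $\pi_1(M)=\pi_1(Y)$ is finite by Myers' theorem, so we may pass to the universal cover of $X$, which is again AC. It is not contractible, hence not flat, and therefore not a symmetric space.

Suppose it is a Riemannian product. One factor is not flat. Since the curvature decays, the other factor is compact, and this contradicts Euclidean volume growth.

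By Berger's theorem \cite[Chapter 10]{Besse}, in dimension greater than $8$ the only remaining alternatives are $SU(\frac{n+1}2)$ and $Sp(\frac{n+1}4)$. In these cases the parallel 2-forms span a space of dimension $1$ or $3$, and the nonzero ones are nondegenerate. The group $SO(N+1)$ acts trivially on so small a space. But an $SO(N+1)$-invariant 2-form at a point of the zero section has $\R^{N+1}$ in its kernel. This is a contradiction.
\end{proof}

\begin{lemma}\label{stable}
For large $N$, the operator $\nabla^*\nabla-2\mathring R$ of $G_N$ is nonnegative on compactly supported symmetric 2-tensors.
\end{lemma}
\begin{proof}
The difference of the curvature tensors of $G_N$ and $\tG$ involves no traces. So $|\Rm(G_N)|\le K/(1+\tau)$ after enlarging $K$. Since $W=0$, we have
\[
\Delta_{G_N}\tau=G_N^{ab}(\nabla^2_{\tG}\tau)_{ab}=1+o(1)
\]
by \eqref{tau}. Hence \eqref{barrier} holds for $G_N$ with $\beta=2K+3$. A positive supersolution implies
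\[
\int|\nabla\varphi|^2\ge(2K+1)\int\frac{\varphi^2}{1+\tau}
\]
for compactly supported $\varphi$. Take for $\varphi$ the norm of the tensor and use Kato's inequality.
\end{proof}

Theorem \ref{main2} follows from Lemmas \ref{AC}, \ref{holonomy} and \ref{stable}.

\section{Families of Ricci-flat Metrics}\label{families}
To count parameters, we first show that the zero section can be recovered from the metric.

\begin{lemma}\label{zero}
For large $N$, a homothety between two $O(N+1)$-invariant AC Ricci-flat metrics on $X$ preserves $Z$.
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the isometry group of such a metric and let $H=SO(N+1)$. The group $\mathcal K$ is compact, since it preserves the compact set on which $|\Rm|$ is largest. For $z\in Z$ the space $T_z(\mathcal Kz)$ is $H$-invariant. So it either contains the normal space $\R^{N+1}$ or lies in $T_zZ$.

In the first case $\mathcal KZ$ has interior points, so it contains a principal orbit. Then every isotropy group contains a conjugate of $H$. Every orbit therefore meets the fixed point set $Z$ of $H$, which is impossible because $X$ is not compact.

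So all Killing fields are tangent to $Z$. A Killing field that vanishes on $Z$ is determined by its derivative on one normal space. Hence these fields form exactly the Lie algebra of $H$. This is an ideal of codimension at most $m(m+1)/2$, so for large $N$ it is the only ideal isomorphic to $\mathfrak{so}(N+1)$. Its zero set is $Z$.
\end{proof}

We normalize such metrics by $\mathrm{vol}(Z)=1$, and we give the set of homothety classes the topology of Gromov--Hausdorff convergence of the pairs $(X,Z)$. Dimension means covering dimension.

\begin{lemma}\label{continuity}
Let $(g_u(\tau),f_u(\tau))$ be a compact family of solutions of \eqref{flow}, continuous in $C^\infty_{\mathrm{loc}}$, which satisfy \eqref{rate} with the same admissible soliton and uniform constants. Then Theorem \ref{main1} holds uniformly in $u$, and $G_{N,u}$ is continuous in $u$. The construction commutes with diffeomorphisms of $M$ that preserve $(g_*,f_*)$ and $(g_N,f_N)$.
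\end{lemma}
\begin{proof}
All constants above are uniform in $u$. After $\delta$ is decreased, $\tG$, $\Ric(\tG)$ and $L-L_\cC$ depend continuously on $u$ in the weighted norms in which they were estimated. So do $\mathcal R$ and the fixed point in Lemma \ref{fixed}. The atlas and the partition of unity were used only to define norms. The operator $\mathcal R$ and the iteration starting from $h=0$ do not depend on them, which gives the last claim.
\end{proof}

We use the unstable manifold theorem in the following form \cite[\S9.1]{Lun}. Consider a stationary point of a smooth autonomous parabolic system on a closed manifold, possibly coupled to an ODE. The small solutions on $(-\infty,0]$ that converge to it at a fixed small exponential rate form a smooth manifold. Its tangent space is the sum of the generalized eigenspaces of the linearization whose eigenvalues have positive real part. By parabolic regularity, the convergence is exponential in every $C^k$.

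\begin{lemma}\label{coindex}
Part (1) of Theorem \ref{main3} holds.
\end{lemma}
\begin{proof}
Consider the normalized Ricci--DeTurck flow
\[
\partial_t\hat g=-2\Ric(\hat g)+\hat g+\mathcal L_V\hat g,
\]
where $V$ is DeTurck's vector field relative to $g_*$. Its linearization at $g_*$ is $-\nabla^*\nabla+2\mathring R$. For $u$ in a small closed ball $B\subset E$ we thus obtain solutions $\hat g_u(t)$, $t\le0$, that converge exponentially to $g_*$. They depend smoothly and $I$-equivariantly on $u$, and $\hat g_u(0)=g_*+u+O(|u|^2)$. The field $V$ decays exponentially, so it is removed by diffeomorphisms that tend to the identity exponentially as $t\to-\infty$. Setting $1+\tau=e^{-t}$ and multiplying by $1+\tau$, we get ancient Ricci flows $g_u(\tau)$ as in Lemma \ref{continuity}, with $f_u=0$. Each $g_u(0)$ is isometric to $\hat g_u(0)$.

Rescale $\hat g_u(0)$ to the volume of $g_*$, and move it into Ebin's slice through $g_*$ \cite{Ebin}. Since $u$ is transverse and traceless, this changes it by $O(|u|^2)$. For small $B$ we obtain an equivariant embedding of $B$ into the slice. Two points of the slice are isometric only if they lie in the same $I$-orbit. So $g_u(0)$ and $g_{u'}(0)$ are homothetic only if $u'\in Iu$.

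By Lemma \ref{continuity}, $u\mapsto G_{N,u}$ induces a continuous map $\Phi_N$ from $B/I$ to homothety classes of Ricci-flat metrics. Suppose $\Phi_N(u_N)=\Phi_N(u_N')$ along a sequence $N\to\infty$, with $u_N\to u$ and $u_N'\to u'$. By Lemma \ref{zero} and Theorem \ref{main1}, the metrics $g_u(0)$ and $g_{u'}(0)$ are homothetic, so $u'\in Iu$. Hence the diameters of the fibres of $\Phi_N$ tend to zero.

A compact metric space that admits maps with arbitrarily small fibres onto compact metric spaces of dimension at most $d$ has dimension at most $d$ \cite{HW}. Therefore $\dim\Phi_N(B/I)\ge\dim(B/I)=\dim(E/I)$ for all large $N$. The cone and the holonomy are given by Theorem \ref{main2}.
\end{proof}

\begin{lemma}\label{kahler}
Let $g_*$ be K\"ahler--Einstein. Every K\"ahler class contains the metric $g(0)$ of an ancient K\"ahler--Ricci flow that emanates from $g_*$.
\end{lemma}
\begin{proof}
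Let $\omega_*$ be the K\"ahler form of $g_*$, let $\theta$ be a K\"ahler form in the given class, and put $d=m/2$. Set $t=-\log\tau$ and $\sigma=e^t$. The forms
\[
\omega(\tau)=\theta+\tau(\omega_*+i\partial\bar\partial\varphi)
\]
solve $\partial_\tau g=2\Ric(g)$ provided that
\[
\partial_t\varphi=\varphi+2\log\frac{(\omega_*+\sigma\theta+i\partial\bar\partial\varphi)^d}{\omega_*^d},\qquad \partial_t\sigma=\sigma .
\]
This is an autonomous parabolic system with stationary point $(\varphi,\sigma)=(0,0)$. Its linearization is triangular, so it has a generalized eigenvector with eigenvalue $1$ and nonzero $\sigma$-component. The unstable manifold therefore contains a solution with $\sigma>0$. After a translation in $t$ we have $\sigma=e^t$.

We obtain a K\"ahler--Ricci flow for large $\tau$ that satisfies \eqref{rate} with $f=0$. By \cite{TZ}, the K\"ahler--Ricci flow on a closed manifold stays smooth as long as its cohomology class is K\"ahler. The class $[\theta]+\tau[\omega_*]$ is K\"ahler for all $\tau\ge0$, so the flow extends smoothly to $\tau=0$.
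\end{proof}

Applying Theorems \ref{main1} and \ref{main2} to the flow of Lemma \ref{kahler} gives part (2) of Theorem \ref{main3}. With Lemma \ref{coindex}, the proof of that theorem is finished.

\begin{thebibliography}{99}
\bibitem{BB} L.~B\'erard-Bergery. Sur de nouvelles vari\'et\'es riemanniennes d'Einstein. \emph{Publ. Inst. \'Elie Cartan}, 6:1--60, 1982.
\bibitem{Besse} A.~L. Besse. \emph{Einstein manifolds}. Springer, 1987.
\bibitem{BO} O.~Biquard and T.~Ozuch. Instability of conformally K\"ahler, Einstein metrics. arXiv:2310.10109.
\bibitem{Bohm} C.~B\"ohm. Non-compact cohomogeneity one Einstein manifolds. \emph{Bull. Soc. Math. France}, 127:135--177, 1999.
\bibitem{BS} R.~L. Bryant and S.~M. Salamon. On the construction of some complete metrics with exceptional holonomy. \emph{Duke Math. J.}, 58:829--850, 1989.
\bibitem{BR} I.~Bustamante and M.~Reiris. Deriving Perelman's entropy from Colding's monotonic volume. Preprint, 2025.
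\bibitem{CT} E.~Cabezas-Rivas and P.~M. Topping. The canonical shrinking soliton associated to a Ricci flow. \emph{Calc. Var. Partial Differential Equations}, 43:173--184, 2012.
\bibitem{CD} P.~Cannarsa and G.~Da~Prato. Infinite-dimensional elliptic equations with H\"older-continuous coefficients. \emph{Adv. Differential Equations}, 1:425--452, 1996.
\bibitem{CHI} H.-D. Cao, R.~Hamilton, and T.~Ilmanen. Gaussian densities and stability for some Ricci solitons. arXiv:math/0404165.
\bibitem{Case} J.~S. Case. Smooth metric measure spaces and quasi-Einstein metrics. \emph{Internat. J. Math.}, 23:1250110, 2012.
\bibitem{Chi} H.~Chi. Invariant Ricci-flat metrics of cohomogeneity one with Wallach spaces as principal orbits. arXiv:1903.01643.
\bibitem{Ebin} D.~G. Ebin. The manifold of Riemannian metrics. \emph{Proc. Sympos. Pure Math.}, 15:11--40, 1970.
\bibitem{FLW} P.~Figueras, J.~Lucietti, and T.~Wiseman. Ricci solitons, Ricci flow, and strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua. \emph{Classical Quantum Gravity}, 28:215018, 2011.
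\bibitem{HW} W.~Hurewicz and H.~Wallman. \emph{Dimension theory}. Princeton University Press, 1941.
\bibitem{LS} M.~Li and S.~Sun. Gravitational instantons and harmonic maps. arXiv:2507.15284.
\bibitem{LPP} H.~L\"u, D.~N. Page, and C.~N. Pope. New inhomogeneous Einstein metrics on sphere bundles over Einstein--K\"ahler manifolds. \emph{Phys. Lett. B}, 593:218--226, 2004.
\bibitem{Lun} A.~Lunardi. \emph{Analytic semigroups and optimal regularity in parabolic problems}. Birkh\"auser, 1995.
\bibitem{Lun96} A.~Lunardi. An interpolation method to characterize domains of generators of semigroups. \emph{Semigroup Forum}, 53:321--329, 1996.
\bibitem{Oz} T.~Ozuch. Stability of gravitational instantons with a bounded Killing vector field. arXiv:2608.31008.
\bibitem{Per} G.~Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.
\bibitem{PZ} E.~Priola and L.~Zambotti. New optimal regularity results for infinite-dimensional elliptic equations. \emph{Boll. Unione Mat. Ital. B (8)}, 3:411--429, 2000.
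\bibitem{SS} P.~Schwahn and U.~Semmelmann. Einstein metrics, their moduli spaces and stability. arXiv:2507.18463.
\bibitem{Shi} W.-X. Shi. Deforming the metric on complete Riemannian manifolds. \emph{J. Differential Geom.}, 30:223--301, 1989.
\bibitem{TY} G.~Tian and S.-T. Yau. Complete K\"ahler manifolds with zero Ricci curvature II. \emph{Invent. Math.}, 106:27--60, 1991.
\bibitem{TZ} G.~Tian and Z.~Zhang. On the K\"ahler--Ricci flow on projective manifolds of general type. \emph{Chinese Ann. Math. Ser. B}, 27:179--192, 2006.
\bibitem{Ver} G.~Verger. Instability of B\"ohm's Einstein metrics. arXiv:2608.25865.
\bibitem{Wink} M.~Wink. Cohomogeneity one Ricci solitons from Hopf fibrations. arXiv:1706.09712.
\end{thebibliography}
\end{document}
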